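# Local graph clustering without the Cheeger loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local clustering algorithm receives one random vertex of an unknown set of volume at most $k$ and conductance $\phi$. It must find a set of small conductance in time independent of the size of the graph. Known algorithms that run in time polynomial in $k$ and handle arbitrary target sets guarantee only conductance of order $\sqrt\phi$. We remove this loss. A deterministic algorithm running in time $k^{O(1/\varepsilon)}$ returns a set that contains the seed and has expected conductance at most $(1+\varepsilon)\phi$. We prove that $k^{\Omega(1/\varepsilon)}$ queries are necessary. In time $\mathrm{poly}(k)$ we also obtain conductance $O(\phi\log k)$ with volume at most $k$. Finally, up to factors polynomial in $1/\phi$, time $k^{2+\varepsilon}$ gives conductance $O(\phi/\varepsilon)$, and time $k^{1+\gamma}$ gives conductance $O_\gamma(\phi^{1/2+\Omega(\sqrt\gamma)})$. All the algorithms use one nonlinear variant of personalized PageRank.

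## 1. Introduction

Let $G=(V,E)$ be a finite, connected, unweighted graph with degrees $d_x$. For $S\subseteq V$, let $E(S)$ be the set of edges inside $S$ and $\partial S$ the set of edges leaving $S$. Put
$$\operatorname{vol}(S)=\sum_{x\in S}d_x,\qquad \phi(S)=\frac{|\partial S|}{\operatorname{vol}(S)}.$$
Fix an integer $k\ge2$. Call $S$ **$k$-small** if $\emptyset\ne S\ne V$ and $\operatorname{vol}(S)\le k$. Such a set has $|\partial S|\ge1$. We write $x\sim S$ for a vertex of $S$ drawn with probability proportional to its degree.

A *local algorithm* receives $k$ and a seed vertex of degree at most $k$. It may query the degree and the neighbors of any vertex it has seen, and it outputs a nonempty set of seen vertices. Running time counts queries and arithmetic operations, including real powers.

### Previous results

Mahoney, Orecchia and Vishnoi [MOV] ask for the set of least conductance that contains a given seed and has volume at most $k$. Their locally biased spectral program, solved by a personalized PageRank vector, finds a cut of conductance $O(\sqrt\phi)$, where $\phi$ is the optimum. It reads the whole graph and, as they note, does not bound the volume of the output.

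Local algorithms began with Spielman and Teng [ST]. For an arbitrary $k$-small target $S$ of conductance $\phi$ and a seed $x\sim S$, the best guarantees known to me are as follows.

- Conductance $O(\sqrt{\phi\log k})$ with volume $O(k)$, by PageRank or evolving sets [ACL, AP]. The running time has recently been improved [CWY], down to $k^{1+o(1)}$ with an idealized linear solver [LXYZ].
- Conductance $O(\sqrt{\phi/\varepsilon})$ with volume $O(k^{1+\varepsilon})$, due to Kwok and Lau [KL] and Oveis Gharan and Trevisan [OT].

The square root, known as the *Cheeger barrier*, has been beaten under extra hypotheses. One may assume that the target is internally well connected [ZLM, OZ], or that it satisfies a weaker connectivity condition together with a smoothness condition [WFHMR]. Alternatively, one may start from a seed set that already overlaps the target substantially [OZ, FWY, LG].

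Algorithms that read the whole $n$-vertex graph achieve ratio $O(\log n)$ [R, B+], or a ratio polylogarithmic in the size of the cut [ALLS]. Wang et al. [WFHMR] remark that it is unclear whether flow and semidefinite methods of this quality can be localized.

### New results

The main theorem says that, up to a factor $1+\varepsilon$, locality costs nothing.

**Theorem 1 (localization).** Let $0<\varepsilon\le1$. There is a deterministic local algorithm that, given a seed $x$, computes in time $k^{O(1/\varepsilon)}$ a set $N(x)\ni x$ of volume $k^{O(1/\varepsilon)}$, with the following property. Every $k$-small set $S$ has a partition $\mathcal P$ such that
$$\sum_{P\in\mathcal P}|\partial P|\le(1+\varepsilon)|\partial S|,\qquad\text{and}\qquad P\subseteq N(x)\ \text{ whenever } x\in P\in\mathcal P .$$

**Theorem 2 (local clustering).** For each row below there is a local algorithm that outputs a set $T_x$ containing its seed $x$ and satisfies the stated bounds for every $k$-small set $S$.

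| | $\mathbb E_{x\sim S}\,\phi(T_x)$ at most | $\operatorname{vol}(T_x)$ at most | cost |
|---|---|---|---|
| (a) | $(1+\varepsilon)\,\phi(S)$ | $k^{O(1/\varepsilon)}$ | time $k^{O(1/\varepsilon)}$ |
| (b) | $O(\log k)\,\phi(S)$ | $k$ | time $k^{O(1)}$ |
| (c) | $(1+\varepsilon)\,\phi(S)$ | $k$ | $k^{O(1/\varepsilon)}$ queries |

To my knowledge, a constant-factor approximation with volume $\mathrm{poly}(k)$, as in (a), was not known even for polynomial-time algorithms that read the whole graph.

**Theorem 3 (lower bound).** Let $0<\varepsilon\le1/3$ and $k\ge144/\varepsilon^2$. There are arbitrarily large cubic graphs containing a $k$-small set $S$ with the following property. Permute the vertex names and the adjacency lists at random. Then any randomized local algorithm that starts in $S$ and makes at most $Q\ge1$ queries outputs a set of conductance at most $(1+\varepsilon)\phi(S)$ with probability $O(Q^2k^{-1/(12\varepsilon)})$.

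By Markov's inequality, expected ratio $1+\varepsilon/2$ implies ratio at most $1+\varepsilon$ with probability at least $\varepsilon/4$. So for fixed small $\varepsilon$, the query complexity of $(1+\varepsilon)$-approximate local clustering is $k^{\Theta(1/\varepsilon)}$.

The exponents in Theorem 2 are large. The next theorem has small exponents, but its output need not contain the seed.

**Theorem 4 (trade-off).** Let $q\in[0,1]$ and $\varepsilon,\phi_0\in(0,1]$, and put $r=1+q^2+\varepsilon$. There is a deterministic local algorithm that, from a seed $v$, runs in time $(k^r/\phi_0^3)^{1+o(1)}$ and outputs a set $T_v$ of volume $O(k^r/\phi_0)$. For every $k$-small $S$ with $\phi(S)\le\phi_0$ and every $\delta\in(0,1)$,
$$\Pr_{v\sim S}\left[\phi(T_v)>\frac{28}{\delta}\Big(\frac{\phi_0}{\varepsilon}\Big)^{1/(2-q)}\right]<\delta .$$

The choice $q=0$ recovers [KL, OT], apart from powers of $1/\phi_0$ in the time and volume. For fixed $\varepsilon$ and $\delta$, the choice $q=1/2$ gives conductance $O(\phi_0^{2/3})$ with $r=5/4+\varepsilon$, and $q=1$ gives $O(\phi_0)$ with $r=2+\varepsilon$. Taking $q^2=\varepsilon=\gamma/2$ breaks the Cheeger barrier with $r=1+\gamma$, for every $\gamma\in(0,1]$.

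### The method

We modify PageRank so that an edge carries nearly its full capacity even when the heights of its endpoints differ only slightly. Each seed $v$ produces a height function $h_v$. Almost all of the mass of this diffusion may leave $S$, so the usual escape-probability analysis does not apply.

Instead we let the seeds in $S$ compete. We prove that the functions $h_v/\sum_{u\in S}h_u$ form a partition of unity on $S$ with small total variation (Section 3). Hence the explored regions contain good sets, and a minimum cut computation extracts them. A reciprocity inequality (Section 5) then lets each vertex find the seed that captured it.

Several ingredients have precedents. The procedure is modeled on the push algorithm [ACL]. Nonlinear pushes appear in [LG], and height-dependent capacities in [WFHMR]. For $q=1$, our equation is a regularized discrete form of $\operatorname{div}(h^r\nabla h/|\nabla h|)=0$. With $u=-r\ln h$, this is the level-set equation of inverse mean curvature flow [HI, Mo]. Testing a supersolution against a negative power of itself is a classical device of elliptic theory.

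## 2. A nonlinear PageRank

Fix parameters $q\in[0,1]$, $r\ge1$, $\alpha\in(0,1]$ and $0<\sigma\le1/(2r)$. For $s\in[0,1]$ let
$$\chi(s)=\frac{s}{\max(s,\sigma)^q}\in[0,1].$$
Define an antisymmetric flux between positive heights by
$$F(a,b)=a^r\chi(1-b/a)\quad\text{for }a\ge b,\qquad F(b,a)=-F(a,b).$$
Note that $F(a,b)\le a^r$ always. For $h:V\to(0,\infty)$ put
$$\mathcal Lh(x)=\sum_{y:\,xy\in E}F(h(x),h(y)).$$
Call $h$ a **supersolution** if $\mathcal Lh(x)+\alpha d_xh(x)^r\ge0$ for all $x$. Positive constants are supersolutions. When $q=0$ and $r=1$, the operator on the left is $L+\alpha D$, the PageRank operator in [MOV].

> **Grow$(v,\theta)$**, for $0<\theta<1$. Let $\tau=\alpha\sigma/12$. Start with $h(v)=1$ and $h=\theta$ elsewhere. While some $x\ne v$ has $\mathcal Lh(x)<-\alpha d_xh(x)^r$, multiply $h(x)$ by $1+\tau$. Return $h_v=h$ and $U_v=\{x:h(x)>\theta\}$.

The vertex to be raised is chosen by any fixed deterministic rule.

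**Lemma 5.** Grow terminates in time $\widetilde O(d_v/(\alpha^2\sigma\theta^r))$. Its output satisfies $\theta\le h_v\le1$, $\operatorname{vol}(U_v)\le3d_v/(\alpha\theta^r)$, and
$$\mathcal Lh_v(x)+\alpha d_xh_v(x)^r\ge\alpha d_v\mathbf 1_{x=v}\qquad(x\in V),\tag{1}$$
$$\mathcal Lh_v(x)+\tfrac\alpha2 d_xh_v(x)^r\le2d_v\mathbf 1_{x=v}\qquad(x\in U_v).\tag{2}$$

*Proof.* Write $F(a,b)=a^rf(\ln(a/b))$, where
$$f(t)=\chi(1-e^{-t})\ \ (t\ge0),\qquad f(t)=-e^{-rt}\chi(1-e^{t})\ \ (t<0).$$
The function $f$ is continuous, piecewise smooth, nondecreasing, and at most $1$. Away from the breakpoint, $\chi'(s)\le\chi(s)/s\le1/\sigma$. So $f'(t)\le1/\sigma$ for $t>0$.

For $t<0$ and $s=1-e^t$ we have $f'(t)\le r|f(t)|+e^{-rt}\chi'(s)$. The last term is at most $|f(t)|/\sigma$ if $s>\sigma$, and at most $(1-\sigma)^{-r}/\sigma\le2/\sigma$ if $s<\sigma$. In all cases $f'\le\frac2\sigma(2-f)$. Therefore
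$$2-f(t+\ln(1+\tau))\ge e^{-2\tau/\sigma}(2-f(t))\ge(1-\alpha/6)(2-f(t)).$$

Average this over the edges at a vertex $x$ that is being raised. The quantity $2-\mathcal Lh(x)/(d_xh(x)^r)$ exceeds $2+\alpha$ before the raise. Afterwards it is at least $(1-\alpha/6)(2+\alpha)\ge2+\alpha/2$. Raising other vertices can only decrease $\mathcal Lh(x)$. So at all times, with $U=\{h>\theta\}$,
$$\mathcal Lh(x)\le-\tfrac\alpha2d_xh(x)^r\qquad(x\in U\setminus\{v\}).\tag{3}$$

Since $\mathcal Lh\ge0$ at a maximum of $h$, (3) forces $h\le1$. Hence $0\le\mathcal Lh(v)\le d_v$. The sum of $\mathcal Lh$ over $U$ is the flux leaving $U$, which is nonnegative. Together with (3), this gives
$$\sum_{x\in U}d_xh(x)^r\le d_v+2d_v/\alpha\le3d_v/\alpha .$$
The volume bound follows.

Maintain the values of $\mathcal Lh$ on $U$ and its neighbors; all other values are zero. A raise at $x$ then costs $O(d_x)$ dictionary operations. After $j$ raises at $x$ we have $j\tau\le h(x)/\theta\le(h(x)/\theta)^r$. So the total number of operations is $O(d_v/(\alpha\tau\theta^r))$. Finally, (1) and (2) follow from the stopping rule, (3), and the bounds on $\mathcal Lh(v)$. ∎

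We extract sets by the standard method of [GGT, LR].

**Lemma 6.** Given a nonempty set $U$ of volume $M$, one can find a nonempty $T\subseteq U$ of least conductance deterministically in time $M^{1+o(1)}$. One may also require $T$ to contain a given vertex of $U$.

*Proof.* Minimizing $|\partial T|+\lambda\operatorname{vol}(U\setminus T)$ over $T\subseteq U$ is a minimum cut problem with $O(M)$ edges. A required vertex is merged with the source. The minimum is below $\lambda\operatorname{vol}(U)$ exactly when some permitted $T$ has $\phi(T)<\lambda$. Distinct conductances differ by at least $M^{-2}$, so binary search needs $O(\log M)$ maximum flows with polynomially bounded integer capacities. Each takes deterministic time $M^{1+o(1)}$ [vdB+]. ∎

## 3. Supersolutions give a slowly varying partition of unity

In this section $r=1+q^2+\kappa$ with $\kappa>0$. The central step is an inequality for a single edge.

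**Lemma 7.** Let $a_i,b_i>0$ for $i$ in a finite nonempty set. Put $p_i=a_i/\sum_ja_j$, $p'_i=b_i/\sum_jb_j$, and $\Delta=\frac12\sum_i|p_i-p'_i|$. Then
$$\mathcal D:=\sum_iF(a_i,b_i)\left(\frac{p'_i}{b_i^r}-\frac{p_i}{a_i^r}\right)\ \ge\ \kappa\,(\Delta^{2-q}-\sigma).$$

*Proof.* Both sides are unchanged when $a$ and $b$ are swapped or scaled by a common factor. So assume $\sum b_i=1$ and $\sum a_i=1/(1-m)$ with $0\le m<1$. Then $p'_i=b_i$ and $p_i=(1-m)a_i$.

Let $I^+=\{i:a_i\ge b_i\}$, and let $I^-$ be its complement. Define $s_i\in[0,1)$ by $b_i=(1-s_i)a_i$ on $I^+$ and $a_i=(1-s_i)b_i$ on $I^-$. Then
$$p_i-p'_i=a_i(s_i-m)\le p_is_i\quad(i\in I^+),\qquad p'_i-p_i=b_i(m+s_i-ms_i)\ge0\quad(i\in I^-).$$
Since $p$ and $p'$ both sum to $1$, it follows that
$$\Delta\le\sum_{I^+}p_is_i,\qquad\sum_{I^-}b_i(m+s_i-ms_i)\le\sum_{I^+}a_is_i.\tag{4}$$

For $i\in I^+$, the $i$th term of $\mathcal D$ is
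$$a_i\chi(s_i)\big[(1-s_i)^{1-r}-(1-m)\big]\ \ge\ a_i\chi(s_i)\big[m+(q^2+\kappa)s_i\big].\tag{5}$$
For $i\in I^-$, it is
$$b_i\chi(s_i)\big[(1-m)(1-s_i)^{1-r}-1\big]\ \ge\ -m\,b_i\chi(s_i).\tag{6}$$

We claim that some $\mu\ge0$ satisfies, for all $s\in[0,1]$,
$$\chi(s)(m+q^2s)\ge\mu s\qquad\text{and}\qquad m\chi(s)\le\mu(m+s-ms).\tag{7}$$
If $q=0$ or $m=0$, take $\mu=m$. Otherwise let $\rho=\min\{1,\max\{\sigma,m/q\}\}$ and $\mu=m\rho^{-q}$.

*First inequality of (7).* If $s\le\rho$, then $\chi(s)\ge s\rho^{-q}$, which suffices. If $s>\rho$, then $\chi(s)=s^{1-q}$, and $\rho\ge m/q$ because $\rho<1$. Hence $(s/\rho)^q\le1+qs/\rho\le1+q^2s/m$. Multiply by $ms^{1-q}$.

*Second inequality of (7).* If $\rho=\sigma$, then $\rho^q\chi(s)\le s\le m+s-ms$. Otherwise $q\rho\le m$, and the weighted AM–GM inequality gives
$$\rho^q\chi(s)\le\rho^qs^{1-q}\le q\rho+(1-q)s\le q\rho+(1-q\rho)s\le m+(1-m)s .$$
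This proves the claim.

Combining (4)–(7),
$$\mathcal D\ge\kappa\sum_{I^+}a_i\chi(s_i)s_i+\mu\Big[\sum_{I^+}a_is_i-\sum_{I^-}b_i(m+s_i-ms_i)\Big]\ge\kappa\sum_{I^+}p_i\chi(s_i)s_i .$$
Finally, $\chi(s)s\ge s^{2-q}-\sigma$. Jensen's inequality and (4) give $\sum_{I^+}p_is_i^{2-q}\ge\Delta^{2-q}$. ∎

**Proposition 8.** Let $(h_i)$ be a finite nonempty family of supersolutions. Put
$$\eta_i(x)=\frac{h_i(x)}{\sum_jh_j(x)},\qquad\Delta_{xy}=\frac12\sum_i|\eta_i(x)-\eta_i(y)|.$$
Then every $S\subseteq V$ satisfies
$$\sum_{xy\in E(S)}\Delta_{xy}^{2-q}\le\frac{|\partial S|+\alpha\operatorname{vol}(S)}{\kappa}+\frac\sigma2\operatorname{vol}(S).$$

*Proof.* Multiply the supersolution inequality for $h_i$ at $x$ by $\eta_i(x)/h_i(x)^r$, and sum over all $i$ and all $x\in S$. The total is nonnegative. It consists of three kinds of terms.

- The terms containing $\alpha$ sum to $\alpha\operatorname{vol}(S)$.
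- An edge $xy$ with $x\in S$ and $y\notin S$ contributes at most $\sum_i\eta_i(x)=1$, because $F(a,b)\le a^r$.
- An edge $xy\in E(S)$ contributes $-\mathcal D$, where $\mathcal D$ is the quantity in Lemma 7 for $a_i=h_i(x)$ and $b_i=h_i(y)$.

Hence $\kappa\sum_{E(S)}(\Delta_{xy}^{2-q}-\sigma)\le|\partial S|+\alpha\operatorname{vol}(S)$. Now use $|E(S)|\le\operatorname{vol}(S)/2$. ∎

## 4. Proof of Theorem 4

Take $\kappa=\varepsilon$, $\alpha=\phi_0$ and $\sigma=\phi_0/6$. These parameters are allowed because $r\le3$. From the seed $v$, run Grow$(v,\theta_v)$ with $\theta_v=d_v/(4k)$. Output a subset $T_v$ of $U_v$ of least conductance. Since $d_v\theta_v^{-r}\le(4k)^r$, Lemmas 5 and 6 give the time and volume bounds.

Put $\psi=(\phi_0/\varepsilon)^{1/(2-q)}\ge\phi_0$. Let $Z$ be the set of $v\in S$ with $\phi(T_v)>28\psi/\delta$. We may assume $Z\ne\emptyset$.

Apply Proposition 8 to the family consisting of the constant function $1$ and the functions $h_v$, $v\in Z$. It gives $\sum_{E(S)}\Delta_{xy}^{2-q}\le3(\phi_0/\varepsilon)\operatorname{vol}(S)$. By Hölder's inequality,
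$$\sum_{xy\in E(S)}\Delta_{xy}\le3\psi\operatorname{vol}(S).$$

For $v\in Z$ define $w_v=\max(\eta_v-\theta_v,0)\,\mathbf 1_S$. The denominator of $\eta_v$ is at least $1$, so $w_v$ is supported in $U_v$. Truncation does not increase differences, so
$$\sum_{v\in Z}\sum_{xy\in E}|w_v(x)-w_v(y)|\le2\sum_{E(S)}\Delta_{xy}+|\partial S|\le7\psi\operatorname{vol}(S).$$
For $x\in Z$ we have $h_x(x)=1$, and hence $\sum_{v\in Z}\eta_v(x)\ge1/2$. Also $\sum_{v\in Z}\theta_v\le1/4$. Therefore
$$\sum_{v\in Z}\sum_xd_xw_v(x)\ge\operatorname{vol}(Z)/4 .$$

The left sides of the last two displays equal $\sum_v\int_0^1|\partial\{w_v>t\}|\,dt$ and $\sum_v\int_0^1\operatorname{vol}\{w_v>t\}\,dt$. So for some $v\in Z$, some nonempty level set of $w_v$ has conductance at most $28\psi\operatorname{vol}(S)/\operatorname{vol}(Z)$. This set lies in $U_v$. Thus
$$28\psi/\delta<\phi(T_v)\le28\psi\operatorname{vol}(S)/\operatorname{vol}(Z),$$
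which gives $\operatorname{vol}(Z)<\delta\operatorname{vol}(S)$. ∎

## 5. Reciprocity

The linear PageRank kernel $(L+\alpha D)^{-1}$ is symmetric. We need a nonlinear substitute: if $h_v(u)$ is large, then $h_u(v)$ is not too small.

**Lemma 9.** Let $q=1$ and $\sigma=\alpha/(4r)$. The outputs of Grow$(v,\theta)$ and Grow$(u,\theta)$ satisfy
$$\alpha\,h_v(u)^{2r}\le d_v\big(8\,h_u(v)^{r/5}+3\theta^r\big).$$

*Proof.* Since $(1-\sigma)^r\ge1-\alpha/4$, for $a\ge b$ we have
$$F(a,b)=c\,a^r\ \text{ with }c\in[0,1],\quad\text{and }c=1\text{ unless }b^r>(1-\alpha/4)a^r.\tag{8}$$
Put $\vartheta=\theta^r$ and define functions on $V$ by
$$X=h_v^r,\qquad Y=h_u^r,\qquad\Psi=X(X-\vartheta),\qquad\xi=Y^{1/5}\Psi,\qquad\omega=Y^{1/5}X^2\,\mathbf 1_{U_v}.$$
We write their arguments as subscripts. The function $\xi$ is nonnegative and supported in $U_v$. For an edge $xy$ let
$$A_{xy}=F(h_u(x),h_u(y))\Big(\frac{\xi_x}{Y_x}-\frac{\xi_y}{Y_y}\Big),\qquad B_{xy}=F(h_v(x),h_v(y))\Big(\frac{\xi_x}{X_x}-\frac{\xi_y}{X_y}\Big).$$
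Both expressions are symmetric in $x$ and $y$. We claim that
$$A_{xy}\le4B_{xy}+\tfrac\alpha2(\omega_x+\omega_y).\tag{9}$$

Every term of (9) is homogeneous of degree $1/5$ in $Y$. So we may assume $Y_x=1$ and $Y_y=z^5$ with $0<z\le1$. Let $c$ and $c'$ be the coefficients in (8) on this edge for $h_u$ and $h_v$, respectively. Then $A_{xy}=c(\Psi_x-z^{-4}\Psi_y)$.

*Case $X_x=X_y$.* Here $A_{xy}\le0=B_{xy}$.

*Case $X_x>X_y$.* Here $x\in U_v$, and
$$A_{xy}\le\Psi_x-\Psi_y\le2X_x(X_x-X_y),$$
$$B_{xy}=c'X_x\big[(X_x-\vartheta)-z(X_y-\vartheta)\big]\ge c'X_x(X_x-X_y)\ge0 .$$
If $c'=1$, then $A_{xy}\le4B_{xy}$. Otherwise $X_x-X_y\le\alpha X_x/4$, so $A_{xy}\le\frac\alpha2\omega_x$.

*Case $X_x<X_y$.* Here $y\in U_v$, and
$$A_{xy}\le-c(z^{-4}-1)\Psi_y\le0,$$
$$B_{xy}=c'X_y\big[z(X_y-\vartheta)-(X_x-\vartheta)\big]\ge-(1-z)\Psi_y .$$
If $c=1$, then $z^{-4}-1\ge4(1-z)$ gives $A_{xy}\le4B_{xy}$. Otherwise $z^{-5}\le1+\alpha/3$, so $1/z-1\le\alpha/15$. Then
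$$-4B_{xy}\le4(1-z)X_y^2=4(1/z-1)\,\omega_y\le\tfrac\alpha2\omega_y .$$
This proves (9).

Let $M=\sum_xd_x\xi_x$. Multiply (1) for $h_u$ by $\xi/Y$ and sum over $V$. Multiply (2) for $h_v$ by $\xi/X$ and sum over $U_v$. Since $Y_u=X_v=1$, we obtain
$$\sum_{E}A_{xy}\ge\alpha\Psi_u-\alpha M,\qquad\sum_EB_{xy}\le2d_vY_v^{1/5}-\tfrac\alpha2M .$$
Also $X^2\le2\Psi+\vartheta^2$ and $Y\le1$. The volume bound in Lemma 5 therefore gives
$$\tfrac\alpha2\sum_xd_x\omega_x\le\alpha M+\tfrac\alpha2\vartheta^2\operatorname{vol}(U_v)\le\alpha M+\tfrac32d_v\vartheta .$$
Sum (9) over all edges and substitute these three bounds. The terms in $M$ cancel, leaving
$$\alpha\Psi_u\le8d_vY_v^{1/5}+\tfrac32d_v\vartheta .$$
The lemma follows because $X_u^2\le\Psi_u+\vartheta$. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

First assume $\varepsilon\ge1/k$. Set
$$q=1,\quad\kappa=\lceil24/\varepsilon\rceil,\quad r=2+\kappa,\quad\alpha=\frac1k,\quad\sigma=\frac{\alpha}{4r},\quad\zeta=\frac{\varepsilon}{4k^2},\quad\theta=\zeta^{15}.$$
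Let $h_v$ and $U_v$ be the output of Grow$(v,\theta)$. The algorithm returns
$$N(x)=\bigcup\{U_v:\ v\in U_x,\ d_v\le k\}.$$
Since $\theta^{-r}=k^{O(1/\varepsilon)}$, Lemma 5 gives the time and volume bounds. Clearly $x\in N(x)$.

**The partition.** Let $S$ be $k$-small. Apply Proposition 8 to the family $(h_v)_{v\in S}$. Because $|\partial S|\ge1$,
$$\sum_{xy\in E(S)}\Delta_{xy}\le\frac{|\partial S|+1}{\kappa}+\frac1{8r}\le\frac{3|\partial S|}{\kappa}\le\frac\varepsilon8|\partial S| .$$

We round by correlated sampling [KT]. Draw independent uniform pairs $(v_j,t_j)\in S\times[0,1]$ for $j=1,2,\dots$. Give $x\in S$ the center $c(x)=v_j$, where $j$ is the first index with $t_j\le\eta_{v_j}(x)$. Then $\Pr[c(x)=v]=\eta_v(x)$. The first pair accepted by $x$ or $y$ is accepted by both with probability $(1-\Delta_{xy})/(1+\Delta_{xy})$. Hence $\Pr[c(x)\ne c(y)]\le2\Delta_{xy}$.

Call $x$ *light* if $h_{c(x)}(x)<\zeta$. Since $\sum_{v\in S}h_v(x)\ge h_x(x)=1$, this has probability at most $|S|\zeta\le k\zeta$. Make each light vertex a singleton part, and group the other vertices by their centers.

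The expected number of edges of $E(S)$ that join different parts is at most
$$2\sum_{E(S)}\Delta_{xy}+k\zeta\operatorname{vol}(S)\le\frac\varepsilon4|\partial S|+\frac\varepsilon4\le\frac\varepsilon2|\partial S| .\tag{10}$$
Fix an outcome $\mathcal P$ that meets this bound. Each such edge lies in the boundary of two parts, so $\sum_P|\partial P|\le(1+\varepsilon)|\partial S|$.

**Every vertex sees its part.** This is clear for light vertices. Let $P$ be the set of non-light vertices with center $v$, and let $x\in P$. Then $P\subseteq U_v$, since $\zeta>\theta$. Also $d_v\le k$, since $v\in S$. It remains to show that $v\in U_x$.

Suppose not. Then $h_x(v)=\theta$, and Lemma 9 gives
$$\zeta^{2r}/k\le\alpha h_v(x)^{2r}\le k(8\theta^{r/5}+3\theta^r)\le11k\zeta^{3r}.$$
This implies $1\le11k^2\zeta^r\le11k^2\zeta^2<1$, a contradiction. So $P\subseteq N(x)$.

If $\varepsilon<1/k$, run the algorithm with $1/k$ in place of $\varepsilon$. The bound in (10) is then less than $1$. So no edge joins different parts, and $\sum_P|\partial P|=|\partial S|$. ∎

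### Proof of Theorem 2

Let $P(x)$ be the part containing $x$ in the partition from Theorem 1. Then $x\in P(x)\subseteq N(x)$, $\operatorname{vol}(P(x))\le k$, and
$$\mathbb E_{x\sim S}\,\phi(P(x))=\frac{\sum_P|\partial P|}{\operatorname{vol}(S)}\le(1+\varepsilon)\phi(S).$$
It therefore suffices to compete with $P(x)$ inside $N(x)$.

For (a), use Lemma 6 to minimize $\phi(T)$ subject to $x\in T\subseteq N(x)$. For (c), add the constraint $\operatorname{vol}(T)\le k$ and search exhaustively.

For (b), take $\varepsilon=1$. Let $H$ be obtained from $G$ by contracting $V\setminus N(x)$, if it is nonempty, to one vertex. Parallel edges become capacities. This graph has size $k^{O(1)}$ and preserves $|\partial T|$ for every $T\subseteq N(x)$.

We use the cut form of Räcke's theorem [R]. For an $n$-vertex capacitated graph $H$, one can compute in polynomial time a distribution over polynomially many capacitated trees $R$ with leaf set $V(H)$ such that every $T\subseteq V(H)$ satisfies
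$$\operatorname{cap}_H(T)\le\operatorname{cap}_R(T)\ \text{ for all }R,\qquad\mathbb E_R\operatorname{cap}_R(T)\le O(\log n)\operatorname{cap}_H(T).$$
Here $\operatorname{cap}_R(T)$ is the least capacity of a set of tree edges separating $T$ from the other leaves.

For each tree $R$ and each integer $j\le k$, minimize $\operatorname{cap}_R(T)$ subject to $x\in T\subseteq N(x)$ and $\operatorname{vol}(T)=j$. This is a dynamic program over two-colorings of the tree. Its state records the color of a node and the volume of $T$ below that node. Output the candidate of least conductance in $G$.

Some tree has $\operatorname{cap}_R(P(x))\le O(\log k)|\partial P(x)|$. Its candidate for $j=\operatorname{vol}(P(x))$ has conductance at most $O(\log k)\,\phi(P(x))$. ∎

## 7. Proof of Theorem 3

Erdős and Sachs [ES] showed that for every $g_0\ge3$ there is a connected cubic graph of girth at least $g_0$ with at most $2^{g_0+1}$ vertices.

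**The graph.** Let
$$\ell=\lfloor2/(3\varepsilon)\rfloor\ge1/(3\varepsilon),\qquad g_0=\lceil\tfrac12\log_2k\rceil,\qquad g=\ell g_0 .$$
Take a connected cubic graph of girth at least $g_0$ on $n_0\le4\sqrt k$ vertices. Replace each edge by a path with $\ell$ edges, and call the resulting vertex set $S$.

A *decoy* is a connected cubic graph of girth at least $g$, as large as we like, with one edge subdivided once. Join each degree-two vertex of $S$ to the subdivision vertex of its own decoy. The resulting graph $G$ is cubic and has girth at least $g$.

We have $|S|\le\frac32\ell n_0$, so $\operatorname{vol}(S)\le18\ell\sqrt k\le k$. Moreover,
$$\phi(S)=\frac{|S|-n_0}{3|S|}\le\frac13\Big(1-\frac2{3\ell}\Big)\le\frac{1-\varepsilon}3 .$$
A set $T$ that induces a forest has $|\partial T|\ge|T|+2$, so $\phi(T)>1/3>(1+\varepsilon)\phi(S)$. A successful output must therefore contain a cycle.

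**Cycles are hard to find.** We may assume that each query reveals a whole adjacency list, and that the algorithm ends by querying every vertex of its output. It then sees $O(Q)$ vertices.

Define a random map $\pi$ from the rooted infinite cubic tree to $G$. The root maps to the seed. The children of each node map, by an independent uniform bijection, to the neighbors of its image other than the image of its parent.

Run the algorithm on the tree, with random distinct names and a random position for the parent in each list. The set of nodes it sees is independent of $\pi$. As long as $\pi$ is injective on the seen nodes, this run simulates the run on $G$ exactly. If $\pi$ is still injective at the end, the output induces a forest in $G$.

Fix distinct tree nodes $a$ and $b$. If their distance is less than $g$, then $\pi(a)\ne\pi(b)$ by the girth bound. Otherwise one of them, say $b$, lies at least $g/2$ levels below their lowest common ancestor. Let $j=\lceil g/2\rceil-1$, and condition on all bijections except those at the $j$ nearest proper ancestors of $b$.

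This fixes $\pi(a)$. The vertex $\pi(b)$ is the endpoint of a uniform choice among $2^j$ non-backtracking paths of length $j$ from a fixed vertex. These endpoints are distinct because $2j<g$. Hence $\Pr[\pi(a)=\pi(b)]\le2^{-j}$.

A union bound over pairs of seen nodes bounds the success probability by
$$O(Q^22^{-g/2})=O(Q^2k^{-1/(12\varepsilon)}).\qquad∎$$

**Remark (the seed must be typical).** Join the seed by a path of length $\ell$ to the subdivision vertex of a once-subdivided cubic graph on $\Theta(\ell^2)$ vertices. Call the resulting vertex set $S$. Complete all degrees to three with decoys of girth at least $2\ell$. Then $\operatorname{vol}(S)=k=\Theta(\ell^2)$ and $\phi(S)=O(1/\ell)$.

Until it sees the far end of the path, an algorithm behaves as if that end were one more decoy. The argument above shows that seeing this end, or finding a cycle first, has probability $O(Q^22^{-\ell})$. So for a worst-case seed, even conductance $1/3$ requires $2^{\Omega(\sqrt k)}$ queries. The averaging over seeds in Theorem 2 cannot be removed.

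## 8. What remains open

Theorem 4 reaches a constant factor at exponent $2+\varepsilon$. I do not know whether time $k^{1+\varepsilon}\mathrm{poly}(1/\phi)$ suffices. Its dependence on $1/\phi$ is also worse than that of the best linear diffusions. Finally, a constant-factor polynomial-time algorithm with output volume $O(k)$ would refute the Small-Set Expansion Hypothesis (see [KL]). Our results do not decide that hypothesis.
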